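\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\CO}{\mathcal O}
\newcommand{\CT}{\mathcal T}
\newcommand{\CU}{\mathcal U}
\newcommand{\CV}{\mathcal V}
\newcommand{\CW}{\mathcal W}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\inn}{\operatorname{in}}
\newcommand{\out}{\operatorname{out}}
\numberwithin{equation}{section}

\title[Shift embeddability and the groupoid semigroup]{Shift embeddability of group actions and the groupoid semigroup}
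\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37B05, 54F45}
\keywords{Shift embeddability, Groupoid semigroup, Small boundary property}

\begin{document}

\begin{abstract}
In this paper, we use Ma's groupoid semigroup to decide whether finiteness of Meyerovitch's dynamical dimension characterizes the group actions that embed into a cubical shift. We show that it does for every finitely generated group. For countable groups in general it does not: the free group $\F_\infty$ has a free minimal action with the small boundary property, hence of dimension zero, which embeds into no cubical shift. For groups with $r$ generators, we show that the number of coordinates needed to embed all actions of dimension zero grows linearly in $r$.
\end{abstract}
\maketitle

\section{Introduction}
An action of a countable group $\Gamma$ on a compact metrizable space $X$ is called \textit{shift embeddable} if it embeds equivariantly into the cubical shift $([0,1]^n)^\Gamma$ for some $n$. This means that a point can be recovered by sampling finitely many continuous functions along its orbit. Deciding which actions have this property is a central problem of mean dimension theory. Lindenstrauss and Weiss showed in \cite{L-W} that mean dimension is an obstruction, and Lindenstrauss proved in \cite{Lin} that every minimal homeomorphism of finite mean dimension is shift embeddable. The optimal $n$ was found by Gutman and Tsukamoto in \cite{G-T}. Their theorem was extended to $\Z^k$-actions with the marker property in \cite{G-Q-T}, and to free actions of amenable groups with the uniform Rokhlin property and comparison by Naryshkin in \cite{Nar}. See also \cite{G-L}.

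It was long expected that mean dimension and periodic points are the only obstructions. Dranishnikov and Levin refuted this in \cite{D-L}. Meyerovitch then asked in \cite{Mey} for a dimension that captures all obstructions, and proposed an invariant $\dim(X,\Gamma)$, defined for actions of all countable groups by integrating the order of a cover against invariant measures. He showed that it accounts for all known obstructions and that it vanishes exactly for actions with the small boundary property. He also proved that if $\dim(X,\Gamma)<n/2$, then there is a continuous equivariant map into $([0,1]^n)^\Gamma$ which is an isomorphism onto its image for every invariant measure, and an actual embedding when the action is distal. See also \cite{Shi}. This left open whether $\dim(X,\Gamma)<\infty$ implies shift embeddability in general.

In this paper, we settle this problem. Our approach comes from the work of Ma \cite{Ma} on purely infinite groupoids, which builds on \cite{Kerr} and \cite{Ma2}. There, tuples of open sets are compared by cutting and translating, and the comparison is recorded in an ordered monoid called the \textit{groupoid semigroup}. An open cover of $X$ defines an element of this semigroup, and so do $n$ copies of $X$. Roughly speaking, an embedding has to place the former inside the latter, whereas $\dim(X,\Gamma)$ only compares their measures. Thus the problem is about the gap between the order of the semigroup and the order given by invariant measures. For finitely generated groups we show that this gap is bounded, which leads to our first main result.

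\begin{mainthm}[Theorem \ref{thm:fg}]
Let $\Gamma$ be generated by $r\geq1$ elements and act on a compact metrizable space $X$. The action is shift embeddable if and only if $\dim(X,\Gamma)<\infty$. More precisely, it embeds into $([0,1]^n)^\Gamma$ whenever
\[n\geq 2\max\{\dim(X,\Gamma),0\}+12r+4.\]
\end{mainthm}

No amenability, freeness or marker property is assumed here. The factor $2$ is needed already for trivial actions, by the van Kampen--Flores theorem. Our second main result shows that finite generation cannot be dropped, even for free minimal actions of dimension zero. Hence there is an obstruction to shift embeddability which $\dim(X,\Gamma)$ does not detect.

\begin{mainthm}[Theorem \ref{thm:min}]
There is a free minimal action of $\F_\infty$ on a compact metrizable space $X$ which has an invariant probability measure and the small boundary property, so that $\dim(X,\F_\infty)=0$, and which is not shift embeddable.
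\end{mainthm}

The same obstruction shows that the error term in Theorem A has the right order of magnitude.

\begin{mainthm}[Theorem \ref{thm:rank}]
For every $r\geq2$ there is a free action of $\F_r$ with $\dim(X,\F_r)=0$ which does not embed into $([0,1]^{r-1})^{\F_r}$.
\end{mainthm}

In particular, the condition $\dim(X,\Gamma)<n/2$ does not yield an embedding into $([0,1]^n)^\Gamma$ even for $\Gamma=\F_2$.

Failures of comparison for Cantor actions of free groups go back to Ara and Exel \cite{A-E}, and minimal examples were found by Boldrini and Prasad \cite{B-P}. However, an embedding is an arbitrary continuous map, which need not move coordinates by cutting and translating. The main new step towards Theorems B and C is to extract an integer flow on the Cayley tree from such a map, by a minimax over cohomologically essential subsets of a cube. We then analyze this flow by a finite version of the game introduced by Marks in \cite{Marks}. To obtain freeness we adapt the use of auxiliary graphs of large girth from \cite{Hom}. To obtain minimality we freeze coordinates, in the spirit of \cite{L-W}.

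The paper is arranged as follows. Section 2 collects definitions and quoted results. In Section 3, we prove a comparison theorem for the groupoid semigroup, and in Section 4 we deduce Theorem A. In Section 5, we obtain integer flows from embeddings. In Section 6, we construct the actions in Theorems B and C.

\section{Preliminaries}
Throughout, $\Gamma$ is a countable group with identity $1$, acting by homeomorphisms on a non-empty compact metric space $X$. We denote by $M_\Gamma(X)$ the set of invariant Borel probability measures. The group acts on a power $K^\Gamma$ by $(h\xi)_g=\xi_{gh}$. A continuous map $f:X\to K$ gives the equivariant \textit{orbit map} $I_f(x)=(f(gx))_{g\in\Gamma}$, and every continuous equivariant map into $K^\Gamma$ has this form.

For an indexed family $\CV$ of sets, put $\ord(\CV,x)=-1+\sum_{V\in\CV}1_V(x)$.

\begin{defn}[\cite{Mey}]
The \textit{dimension} of the action is
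\[\dim(X,\Gamma)=\sup_{\CU}\ \inf_{\CV}\ \sup_{\mu\in M_\Gamma(X)}\int_X\ord(\CV,x)\,d\mu(x),\]
where $\CU$ runs over the finite open covers of $X$ and $\CV$ over the finite open covers refining $\CU$. It equals $-\infty$ if $M_\Gamma(X)=\emptyset$.
\end{defn}

The action has the \textit{small boundary property} if $X$ has a basis of open sets whose boundaries are null for all $\mu\in M_\Gamma(X)$.

\begin{thm}[\cite{Mey}]\label{thm:mey}
If the action embeds into $([0,1]^n)^\Gamma$, then $\dim(X,\Gamma)\leq n$. If $M_\Gamma(X)\neq\emptyset$, then $\dim(X,\Gamma)=0$ if and only if the action has the small boundary property.
\end{thm}

We use the supremum norm on $\R^d$. The following is a form of Lebesgue's covering by bricks.

\begin{lem}[{\cite[Lemma 2.2]{Mey}}]\label{lem:brick}
For $d\geq1$ and $\eta>0$ there are a locally finite closed cover $\mathcal B$ of $\R^d$ by sets of diameter at most $\eta$ and pairwise disjoint locally finite sets $D_1,\dots,D_d\subset\R$ such that $\ord(\mathcal B,v)\leq\sum_{i=1}^d1_{D_i}(v_i)$ for all $v\in\R^d$.
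\end{lem}

The next lemma divides the order of one cover among several covers. The construction is the Alexander--Whitney approximation of the diagonal.

\begin{lem}\label{lem:split}
Let $\CV=\{V_1,\dots,V_p\}$ be an open cover of $X$ and let $m\geq1$. There are open covers $\{W_{i,1},\dots,W_{i,p}\}$, for $1\leq i\leq m$, such that $\overline{W_{i,v}}\subset V_v$ and the functions $e_i=-1+\sum_v1_{\overline{W_{i,v}}}$ satisfy $\sum_ie_i\leq\ord(\CV,\cdot)$.
\end{lem}
\begin{proof}
Let $(\psi_v)$ be a partition of unity subordinate to $\CV$. For $x\in X$, cut $[0,1]$ into consecutive intervals of lengths $\psi_1(x),\dots,\psi_p(x)$. There are at most $\ord(\CV,x)$ cut points in $(0,1)$. Let $\lambda_{i,v}(x)$ be the length of the intersection of the $v$-th interval with $[(i-1)/m,i/m]$. These functions are continuous and $\sum_v\lambda_{i,v}=1/m$. The number of $v$ with $\lambda_{i,v}(x)>0$ is one more than the number of cut points in $((i-1)/m,i/m)$. Thus the sets $W_{i,v}=\{\lambda_{i,v}>1/(2mp)\}$ are as required.
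\end{proof}

We need two standard facts from \cite{B-C-R}. Projections of semialgebraic sets are semialgebraic. A compact semialgebraic set has a semialgebraic triangulation in which finitely many given semialgebraic subsets are unions of open simplices. Finally, we use Ramanujan graphs in the following form.

\begin{thm}[\cite{LPS}]\label{thm:lps}
Let $p\equiv1\pmod 4$ be a prime and let $R\geq1$. There are a finite group $I$ and elements $c_1,\dots,c_{(p+1)/2}\in I$ which satisfy no non-trivial reduced relation of length at most $R$, such that $\sum_i(c_i+c_i^{-1})$, acting by left translation on the functions of sum zero in $\ell^2(I)$, has norm at most $2\sqrt p$.
\end{thm}

\section{Comparison in the groupoid semigroup}
In this section, we show that invariant measures determine the order of the groupoid semigroup up to a bounded error when $\Gamma$ is finitely generated. We first recall the definition from \cite[Section 4]{Ma} in the case of a transformation groupoid.

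\begin{defn}
For open sets in $X$, write $(A_1,\dots,A_m)\preccurlyeq(B_1,\dots,B_n)$ if the following holds. For all compact sets $K_i\subset A_i$ there are finitely many open sets $O_{i,j}$, elements $g_{i,j}\in\Gamma$ and indices $k_{i,j}$ such that $K_i\subset\bigcup_jO_{i,j}$ and the sets $g_{i,j}O_{i,j}\times\{k_{i,j}\}$ are pairwise disjoint subsets of $\bigsqcup_kB_k\times\{k\}$. This is a preorder. Identifying tuples which dominate each other gives a partially ordered commutative monoid $\CW(X,\Gamma)$ under concatenation, the \textit{groupoid semigroup}.
\end{defn}

Write $[A]$ for the class of an open set $A$, so that $[gA]=[A]$. For a bounded lower semicontinuous function $b:X\to\Z_{\geq0}$, put $[b]=\sum_{k\geq1}[\{b\geq k\}]$. The following lemma is close to a pointwise criterion in \cite[Section 3]{Nar}.

\begin{lem}\label{lem:lsc}
If $b=\sum_i1_{A_i}$ for finitely many open sets $A_i$, then $[b]=\sum_i[A_i]$. Hence $b\mapsto[b]$ is additive and order preserving.
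\end{lem}
\begin{proof}
We first show that $[A]+[B]=[A\cup B]+[A\cap B]$. Given a compact subset of $A$, choose an open neighborhood $A'$ of it with $\overline{A'}\subset A$. Place $A'$ and $B\setminus\overline{A'}$ in $A\cup B$, and place $A\cap B$ in $A\cap B$. The last two sets cover $B$, so this proves ``$\leq$''. Given a compact subset of $A\cap B$, choose an open neighborhood $C$ of it with $\overline C\subset A\cap B$. Place $C$ and $B\setminus\overline C$ in $B$, and place $A$ in $A$. The last two sets cover $A\cup B$, so this proves ``$\geq$''.

Repeated use of this identity turns any tuple into a decreasing one without changing its class or the sum of its indicator functions. A decreasing tuple consists of the level sets of that sum.
\end{proof}

For the rest of this section and in Section 4, let $S$ be a generating set of $\Gamma$ with $r\geq1$ elements.

\begin{lem}\label{lem:hb}
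Let $h:X\to\R$ be bounded and lower semicontinuous with $\int h\,d\mu>0$ for all $\mu\in M_\Gamma(X)$. Then there are continuous functions $\varphi_s>0$, for $s\in S$, such that $h+\sum_s(\varphi_s\circ s^{-1}-\varphi_s)>0$.
\end{lem}
\begin{proof}
Since $h$ is an increasing limit of continuous functions and $M_\Gamma(X)$ is compact, we may assume that $h$ is continuous. Let $V$ be the space of all sums $\sum_s(\varphi_s\circ s^{-1}-\varphi_s)$ with $\varphi_s\in C(X,\R)$. Suppose $h+V$ misses the open cone of strictly positive functions. The Hahn--Banach theorem gives a probability measure $\mu$ which is non-positive on $h+V$. Then $\mu$ vanishes on $V$, so it is invariant, and $\int h\,d\mu\leq0$. This is a contradiction. Adding constants makes the $\varphi_s$ positive.
\end{proof}

The functions $\varphi_s$ form a real flow, whose size we cannot control. We therefore carry it out in many small steps, keeping the accumulated rounding error bounded, much as in the Steinitz rearrangement lemma.

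\begin{prop}\label{prop:comp}
Let $a,b:X\to\Z_{\geq0}$ be bounded, with $a$ upper and $b$ lower semicontinuous. Suppose that $b\geq3r$ and that $\int(b-a)\,d\mu>3r$ for all $\mu\in M_\Gamma(X)$. Then there is a bounded lower semicontinuous $b':X\to\Z_{\geq0}$ with $a\leq b'$ and $[b']\leq[b]$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:hb} there are continuous $\varphi_s>0$ such that $\Delta=\sum_s(\varphi_s\circ s^{-1}-\varphi_s)$ satisfies $b+\Delta>a+3r$. Choose $0=\alpha_0<\dots<\alpha_T=1$ such that $(\alpha_t-\alpha_{t-1})\sum_s\varphi_s<1$ for all $t$, and $\alpha_t/\alpha_{t'}$ is irrational for distinct $t,t'\geq1$.

Let $P_{s,t}$ be the open set of those $x$ for which the interval $(\alpha_{t-1}\varphi_s(x),\alpha_t\varphi_s(x))$ contains a positive integer. Define the closed set $Q_{s,t}\supset P_{s,t}$ in the same way with the closed interval. Each interval contains at most one integer. Moreover, for fixed $s$ and $x$, at most one of the numbers $\alpha_t\varphi_s(x)$ with $t\geq1$ is an integer. Therefore
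\begin{equation}\label{eq:round}
\sum_{i=1}^t1_{P_{s,i}}\geq\alpha_t\varphi_s-2\quad\text{and}\quad\sum_{i=1}^t1_{Q_{s,i}}\leq\alpha_t\varphi_s+1.
\end{equation}
Define integer-valued lower semicontinuous functions by $b_0=b$ and
\[c_t=b_{t-1}-\sum_s1_{Q_{s,t}},\qquad b_t=c_t+\sum_s1_{sP_{s,t}}.\]
Both $b$ and $b+\Delta$ are at least $3r$, and hence so is $b+\alpha_{t-1}\Delta$. Then \eqref{eq:round} gives
\[c_t\geq b+\alpha_{t-1}\Delta-3r-(\alpha_t-\alpha_{t-1})\sum_s\varphi_s>-1.\]
Thus $c_t\geq0$, and Lemma \ref{lem:lsc} yields $[b_t]=[c_t]+\sum_s[P_{s,t}]\leq[b_{t-1}]$. Finally, $b_T\geq b+\Delta-3r\geq a$ by \eqref{eq:round}. Put $b'=b_T$.
\end{proof}

\section{Embeddings for finitely generated groups}
In this section, we prove Theorem A. We store the members of finer and finer covers in $N$ planar coordinates. The idea of encoding data on disjoint translates provided by a subequivalence is taken from \cite{Nar}. Since Proposition \ref{prop:comp} needs $3r$ spare copies of $X$, we keep these in reserve and restore them after each step.

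\begin{defn}
A continuous map $f=(f_1,\dots,f_N):X\to([0,1]^2)^N$ is \textit{admissible} if
\begin{enumerate}[label=(\roman*)]
\item all $f_i$ take values in a finite union $P$ of closed line segments in $(0,1)^2$;
\item there are open sets $R_1,\dots,R_N$ such that each $f_i(R_i)$ is finite and $3r[X]\leq\sum_i[R_i]$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:step}
Suppose $N>\max\{\dim(X,\Gamma),0\}+6r+1$. For every admissible $f$ and $\epsilon>0$ there is an admissible $f''$ such that $\|f-f''\|<\epsilon$ and all fibers of $I_{f''}$ have diameter less than $\epsilon$.
\end{prop}
\begin{proof}
Put $C=\{N+1,\dots,N+3r\}$. By (ii), after shrinking the sets involved, there are finite open covers $\CO_c$ of $X$ for $c\in C$ with the following property. Each $O$ in their disjoint union comes with $g_O\in\Gamma$ and $i_O\leq N$ such that the sets $g_O\overline O\times\{i_O\}$ are pairwise disjoint subsets of $\bigsqcup_iR_i\times\{i\}$. Let $R_i'$ be the union of the $g_OO$ with $i_O=i$. Then $\overline{R_i'}\subset R_i$, and $f_i$ is locally constant on $R_i$.

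Choose a cover $\CV=\{V_1,\dots,V_p\}$ by non-empty open sets of diameter less than $\epsilon$, refining every $\CO_c$, such that $f_i$ is constant on each member meeting $R_i'$ and
\[\int\ord(\CV,x)\,d\mu(x)<N-6r-1\qquad(\mu\in M_\Gamma(X)).\]
The cover can be taken as fine as we wish. Apply Lemma \ref{lem:split} to obtain sets $W_{i,v}$ and functions $e_i$ indexed by $0\leq i\leq N+3r$.

We first make $f$ locally constant on a large set. Fix a retraction $\rho$ of a neighborhood of $P$ onto $P$ and points $x_v\in V_v$. For $1\leq i\leq N$, take a partition of unity $(\chi_{i,v})_v$ subordinate to $(W_{i,v})_v$ and put $f_i'=\rho(\sum_v\chi_{i,v}f_i(x_v))$. If $\CV$ is fine enough, this is well defined and $\|f-f'\|<\epsilon/2$. On the open set $U_i=\{e_i=0\}\cup R_i'$, the function $f_i'$ takes only values of the form $f_i(x_v)$. Put $u=\sum_{i=1}^N1_{U_i}$, so that $u\geq N-\sum_{i=1}^Ne_i$.

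Next we move the reserve into place. For $c\in C$, assign each $v$ to one member of $\CO_c$ containing $V_v$. For $O\in\CO_c$, let $O'$ be the union of the $W_{c,v}$ with $v$ assigned to $O$. Then $\overline{O'}\subset O$, and the sets $O'$ with $O\in\CO_c$ cover $X$. The upper semicontinuous function $\kappa=\sum_O1_{g_O\overline{O'}}$ satisfies $\kappa\leq u$ and $\int\kappa\,d\mu\leq3r+\sum_{c\in C}\int e_c\,d\mu$ for $\mu\in M_\Gamma(X)$. Put
\[b=u-\kappa+3r,\qquad a=1+e_0+3r.\]
Then $b\geq3r$, and $[b]\leq[u-\kappa]+\sum_O[g_OO']\leq[u]$ by Lemma \ref{lem:lsc}. In addition,
\[\int(b-a)\,d\mu\geq N-1-3r-\sum_{i=0}^{N+3r}\int e_i\,d\mu>3r.\]
Since $\sum_v1_{W_{0,v}}+3r\leq a$, Proposition \ref{prop:comp} gives
\[\sum_v[W_{0,v}]+3r[X]\leq\sum_{i=1}^N[U_i].\]

Apply this to compact subsets of the $W_{0,v}$ which cover $X$ and to the $3r$ copies of $X$. We obtain open sets $O_l$, elements $g_l$ and indices $i_l$, for $l$ in a finite set $L_0\sqcup L_1$, such that the sets $g_lO_l\times\{i_l\}$ are pairwise disjoint in $\bigsqcup_iU_i\times\{i\}$. The $O_l$ with $l\in L_0$ cover $X$, and those with $l\in L_1$ form $3r$ covers of $X$. By shrinking and splitting, we may assume for $l\in L_0$ that $O_l$ has diameter less than $\epsilon$ and that $f'_{i_l}$ has a constant value $p_l$ on $g_lO_l$.

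For $l\in L_0$ choose segments $[p_l,q_l]\subset(0,1)^2$ of positive length less than $\epsilon/2$ such that the sets $(p_l,q_l]$ are disjoint from $P$ and from each other. Choose continuous $h_l:X\to[0,1]$ with compact support in $O_l$ such that the sets $\{h_l=1\}$ cover $X$. Define
\[f''_{i_l}(g_lx)=p_l+h_l(x)(q_l-p_l)\qquad(l\in L_0,\ x\in O_l),\]
and let $f_i''=f_i'$ elsewhere. Then $f''$ is continuous and $\|f-f''\|<\epsilon$. It is admissible, with (ii) witnessed by the sets $g_lO_l$ for $l\in L_1$. Suppose $I_{f''}(x)=I_{f''}(x')$, and choose $l\in L_0$ with $h_l(x)=1$. Then $f''_{i_l}(g_lx')=q_l$, which forces $x'\in O_l$. So the fiber of $x$ lies in $O_l$.
\end{proof}

\begin{thm}\label{thm:fg}
Let $\Gamma$ be generated by $r\geq1$ elements. Then $\Gamma\curvearrowright X$ is shift embeddable if and only if $\dim(X,\Gamma)<\infty$. It embeds into $([0,1]^n)^\Gamma$ whenever $n\geq2\max\{\dim(X,\Gamma),0\}+12r+4$.
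\end{thm}
\begin{proof}
Necessity is Theorem \ref{thm:mey}. Suppose $d=\max\{\dim(X,\Gamma),0\}$ is finite and put $N=\lfloor d\rfloor+6r+2$. A constant map with values in $((0,1)^2)^N$ is admissible. Thus the closure of the admissible maps in $C(X,[0,1]^{2N})$ is a non-empty complete metric space. For each $k$, the maps $f$ in it for which $I_f$ separates all pairs at distance at least $1/k$ form an open set by compactness, and a dense set by Proposition \ref{prop:step}. By Baire's theorem, some $I_f$ is injective.
\end{proof}

\section{Integer flows arising from embeddings}
In this section, we study bundles of cubes over certain subshifts of free groups. The subshifts are of the kind associated with separated graphs in \cite{A-E}. For a finite set $S$, let $\F_S$ be the free group on $S$. Its Cayley tree has the edges $\{g,sg\}$ for $s\in S$.

\begin{defn}
A \textit{template} $\CT$ over $S$ consists of a finite non-empty set $\Omega$ of \textit{types}, surjections $\inn_s,\out_s:\Omega\to E_s$ onto a set of \textit{labels} for each $s\in S$, and a finite set $A(\omega)\subset\N$ for each type $\omega$. We require that there be a \textit{weight} $w:\Omega\to\Z_{>0}$ for which $\inn_s^{-1}(\lambda)$ and $\out_s^{-1}(\lambda)$ have the same total weight for all $s$ and $\lambda\in E_s$. Put
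\begin{align*}
Y(\CT)&=\{y\in\Omega^{\F_S}:\out_s(y_g)=\inn_s(y_{sg})\text{ for all }g\in\F_S,\ s\in S\},\\
X(\CT)&=\{(y,\theta)\in Y(\CT)\times([0,1]^\N)^{\F_S}:\theta_g(l)=0\text{ unless }l\in A(y_g)\}.
\end{align*}
For $n\in\Z$ and a finite $J\subset\N$, we call $\CT$ \textit{$(n,J)$-feasible} if there are functions $\varphi_s:E_s\to\Z$ such that
\begin{equation}\label{eq:feas}
|A(\omega)\cap J|+\sum_{s\in S}\big(\varphi_s(\inn_s\omega)-\varphi_s(\out_s\omega)\big)\leq n\qquad(\omega\in\Omega).
\end{equation}
\end{defn}

Since the label maps are onto, every assignment of types to a subtree which obeys the matching rule extends to a point of $Y(\CT)$. In particular, $Y(\CT)$ and $X(\CT)$ are non-empty compact $\F_S$-spaces. Summing \eqref{eq:feas} against the weight shows that no template is $(n,J)$-feasible with $n<0$. The aim of this section is the following result.

\begin{thm}\label{thm:obs}
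Let $\CT$ be a template, $J\subset\N$ a finite set, and $f:X(\CT)\to\R^n$ a continuous map, where $n\geq1$. Suppose that $I_f(y,\theta)\neq I_f(y,\theta')$ whenever $|\theta_1(l)-\theta_1'(l)|=1$ for some $l\in J$. Then $\CT$ is $(n,J)$-feasible.
\end{thm}

We begin with some facts on cubes, which are variants of the theorems of Lebesgue and Lusternik--Schnirelmann. Cohomology is taken with coefficients in $\Z/2$. Let $\Lambda$ be a finite set, $Q=[0,1]^\Lambda$ and $K\subset\Lambda$. Let $\partial_K$ be the set of points of $Q$ having some coordinate in $K$ equal to $0$ or $1$. Let $u_K\in H^{|K|}(Q,\partial_K)$ be the pullback of the generator of $H^{|K|}([0,1]^K,\partial[0,1]^K)$. We call a compact semialgebraic set $C\subset Q$ \textit{$K$-essential} if $u_K$ has non-zero restriction to $(C,C\cap\partial_K)$. For $K=\emptyset$ this means that $C\neq\emptyset$. The cube $Q$ is $K$-essential, and the property passes to larger compact semialgebraic sets.

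\begin{lem}\label{lem:ess}
The following hold.
\begin{enumerate}[label=(\roman*)]
\item If $\Lambda=K\sqcup L$, then every $K$-essential set meets every $L$-essential set.
\item If $\Lambda=K_0\sqcup\dots\sqcup K_p$ and $Q$ is covered by semialgebraic sets $P_0,\dots,P_p$, then some $P_i$ contains a $K_i$-essential set.
\item Let $\mathcal F$ be a finite closed cover of a $K$-essential set $C$. Suppose that for each $k\in K$ no member meets both faces $\{\theta_k=0\}$ and $\{\theta_k=1\}$. Then $\ord(\mathcal F,\theta)\geq|K|$ for some $\theta\in C$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Suppose that $C$ is $K$-essential, $C'$ is $L$-essential and $C\cap C'=\emptyset$. Put $D=((C\cap\partial_K)\times C')\cup(C\times(C'\cap\partial_L))$. For $0\leq t\leq1$ define
\[h_t(a,b)=\big(a_K-(1-t)b_K-\tfrac t2,\ b_L-(1-t)a_L-\tfrac t2\big),\]
where $t/2$ is subtracted from every coordinate. Then $h_0$ has no zero on $C\times C'$, and $h_t$ has no zero on $D$ for $t>0$. So the map of pairs $h_1:(C\times C',D)\to(\R^\Lambda,\R^\Lambda\setminus\{0\})$ is zero in cohomology. But it pulls the generator back to $u_K|_C\times u_L|_{C'}$, which is non-zero by the K\"unneth theorem.

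(ii) We may assume that the $P_i$ are disjoint. Triangulate $Q$ so that all $P_i$ and all faces of $Q$ are unions of open simplices. In the barycentric subdivision, let $C_i$ be the full subcomplex on the vertices lying in $P_i$. Then $C_i\subset P_i$, because the interior of a simplex of the subdivision lies in the same original open simplex as one of its vertices. Let $N_i$ be the set of points whose barycentric coordinates at the vertices of $C_i$ sum to at least $1/(p+1)$. These compact polyhedra cover $Q$. Each $N_i$ deformation retracts onto $C_i$ within closed simplices, and hence within the faces of $Q$.

Suppose no $C_i$ is $K_i$-essential. Then $u_{K_i}$ vanishes on $(N_i,N_i\cap\partial_{K_i})$, so it lifts to $H^*(Q,\partial_{K_i}\cup N_i)$. The product of the lifts lies in $H^*(Q,Q)=0$. This contradicts $u_{K_0}\cdots u_{K_p}=u_\Lambda\neq0$.

(iii) Suppose not. Enlarge the members of $\mathcal F$ to relatively open sets $U$ without changing the nerve or the faces that they meet. Let $(\psi_U)$ be a subordinate partition of unity. Choose a vertex $v_U$ of $[0,1]^K$ lying in every face $\{\theta_k=0\}$ or $\{\theta_k=1\}$, with $k\in K$, that $U$ meets. The map $\sum_U\psi_Uv_U$ is linearly homotopic to the projection $C\to[0,1]^K$ through maps of pairs. Its image lies in finitely many simplices of dimension less than $|K|$, so it misses an interior point. Hence $u_K|_C=0$, a contradiction.
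\end{proof}

We will use these notions for countable $\Lambda$, restricting attention to semialgebraic sets that depend on finitely many coordinates. Such a closed set is called $K$-essential if it is $(K\cap\Lambda')$-essential in $[0,1]^{\Lambda'}$, where $\Lambda'$ is a finite set of coordinates on which it depends. By the K\"unneth theorem, the choice of $\Lambda'$ does not matter.

\begin{prop}\label{prop:flow}
Under the assumptions of Theorem \ref{thm:obs}, there are continuous functions $\psi_s:Y(\CT)\to\Z$ such that
\begin{equation}\label{eq:flow}
|A(y_1)\cap J|+\sum_{s\in S}\big(\psi_s(s^{-1}y)-\psi_s(y)\big)\leq n\qquad(y\in Y(\CT)).
\end{equation}
\end{prop}
\begin{proof}
By compactness there are a finite non-empty $W\subset\F_S$ and $\eta>0$ such that $\max_{h\in W}\|f(hx)-f(hx')\|>3\eta$ for every pair $x,x'$ as in the assumption. By the Stone--Weierstrass theorem, at the cost of replacing $3\eta$ by $\eta$, we may assume that $f(y,\theta)$ depends on finitely many entries of $y$ and $\theta$ and is polynomial in $\theta$. Apply Lemma \ref{lem:brick} to $(\R^n)^W$, obtaining a cover $\mathcal B$ and pairwise disjoint sets $D_{h,c}$ for $h\in W$ and $1\leq c\leq n$. Since $f$ is bounded, only finitely many points of these sets are relevant.

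Fix $y\in Y(\CT)$. Put $\Lambda=\{(g,l):l\in A(y_g)\cap J\}$, and regard $Q=[0,1]^\Lambda$ as a set of points $x=(y,\theta)$ by setting the other coordinates equal to zero. For $x\in Q$, draw an arrow from $g$ to $hg$ for each triple $(g,h,c)$ with $f_c(hgx)\in D_{h,c}$. Because the $D_{h,c}$ are disjoint, at most $n$ arrows end at any vertex. Let $d_g(x)$ be the number of arrows starting at $g$.

Removing an oriented edge $e$ splits the tree into a tail side and a head side. Let $\Phi_e(x)$ be the number of arrows from the tail side to the head side, minus the number in the opposite direction. Then $\Phi_{\bar e}=-\Phi_e$ for the reversed edge $\bar e$. If $e_1,\dots,e_p$ are the edges oriented towards $g$, then
\begin{equation}\label{eq:count}
d_g(x)+\sum_{i=1}^p\Phi_{e_i}(x)\leq n,
\end{equation}
as the left-hand side counts the arrows ending at $g$. The functions $d_g$ and $\Phi_e$ are bounded, integer-valued and semialgebraic, and each depends on finitely many coordinates. Let $K_e\subset\Lambda$ be the set of coordinates on the tail side of $e$, and define
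\[\Psi_e(y)=\min_C\ \max_{x\in C}\Phi_e(x)\in\Z,\]
where $C$ runs over the $K_e$-essential sets. By Lemma \ref{lem:ess}(i), optimal sets for $e$ and $\bar e$ have a common point. Therefore
\begin{equation}\label{eq:anti}
\Psi_e(y)+\Psi_{\bar e}(y)\geq0.
\end{equation}

Let $e_1,\dots,e_p$ be the edges oriented towards $1$, and put $K_0=\{1\}\times(A(y_1)\cap J)$. We claim that
\begin{equation}\label{eq:vertex}
|K_0|+\sum_{i=1}^p\Psi_{e_i}(y)\leq n.
\end{equation}
Otherwise \eqref{eq:count} shows that $Q$ is covered by $P_0=\{d_1<|K_0|\}$ and the sets $P_i=\{\Phi_{e_i}<\Psi_{e_i}(y)\}$. The sets $K_0,K_{e_1},\dots,K_{e_p}$ partition $\Lambda$. For $i\geq1$, the set $P_i$ contains no $K_{e_i}$-essential set by the definition of $\Psi_{e_i}$. So Lemma \ref{lem:ess}(ii) provides a $K_0$-essential set $C\subset P_0$. Pull $\mathcal B$ back to $C$ along $x\mapsto(f(hx))_{h\in W}$. By the choice of $\eta$, no member of this cover meets two opposite faces belonging to a coordinate in $K_0$. Its order at $x$ is at most $d_1(x)<|K_0|$. This contradicts Lemma \ref{lem:ess}(iii) and proves the claim.

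In the definition of $\Psi_e$, we may enlarge $C$ by dropping all restrictions on the coordinates that $\Phi_e$ does not depend on. This keeps $C$ essential and does not change the maximum. Hence $\Psi_e(y)$ is determined by $y$ on a bounded neighborhood of $e$. The construction is also equivariant. Let $\psi_s=\Psi_{(1,s)}$, so that $\Psi_{(s^{-1},1)}(y)=\psi_s(s^{-1}y)$. Then \eqref{eq:flow} follows from \eqref{eq:anti} and \eqref{eq:vertex}.
\end{proof}

Write $Y=Y(\CT)$ and $a(y)=|A(y_1)\cap J|$. After adding constants to make the $\psi_s$ non-negative, \eqref{eq:flow} gives $[a]+c\leq n[Y]+c$ in $\CW(Y,\F_S)$ with $c=\sum_s[\psi_s]$. Thus an arbitrary embedding forces an inequality in the groupoid semigroup of the base. It remains to make the flow depend on the labels alone, for which we use the game of \cite{Marks}.

\begin{proof}[Proof of Theorem \ref{thm:obs}]
Let $\psi_s$ be as in Proposition \ref{prop:flow}, and choose $R$ so that each $\psi_s$ depends only on the ball of radius $R$. For $s\in S$ and $\lambda\in E_s$, consider the following game on the edge $(1,s)$. In round $j=0,\dots,R$, the player Tail assigns types to the vertices on the tail side at distance $j$ from $1$. Then the player Head does so for the vertices on the head side at distance $j$ from $s$. Both obey the matching rule, and they start with $\out_s(y_1)=\lambda=\inn_s(y_s)$. Legal moves always exist. Tail tries to maximize the resulting value of $\psi_s$, and Head tries to minimize it. This is a finite game of perfect information, so it has a value $\varphi_s(\lambda)\in\Z$.

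Given $\omega\in\Omega$, put $y_1=\omega$. For each edge at $1$, consider the corresponding translate of the game, with the label prescribed by $\omega$. Fill the branch beyond that edge by an optimal strategy of the player who owns it. The move of this player in round $j$ concerns vertices at distance $j+1$ from $1$. It depends only on the opponent's moves in rounds up to $j$, which concern vertices at distance at most $j$ from $1$. Thus all branches can be filled together by induction on the distance. Extend the result to $y\in Y(\CT)$. Then $\psi_s(s^{-1}y)\geq\varphi_s(\inn_s\omega)$ and $\psi_s(y)\leq\varphi_s(\out_s\omega)$ for all $s$. Hence \eqref{eq:flow} implies \eqref{eq:feas}.
\end{proof}

\section{Non-embeddable actions with the small boundary property}
In this section, we prove Theorems B and C by taking inverse limits of the spaces $X(\CT)$.

\begin{lem}\label{lem:per}
The points with finite orbit are dense in $X(\CT)$.
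\end{lem}
\begin{proof}
Let $(y,\theta)\in X(\CT)$ and let $B$ be a ball about $1$ in $\F_S$. Give $g\in B$ the type $y_g$, and enlarge $B$ to a set $Z$ with exactly $|B|w(\omega)$ elements of each type $\omega$. For $s\in S$ and $\lambda\in E_s$, the set $Z$ has as many elements with $\out_s=\lambda$ as with $\inn_s=\lambda$. So the partial map $g\mapsto sg$ of $B$ extends to a permutation of $Z$ which obeys the matching rule. Extend $\theta|_B$ by zero to $Z$. Reading types and coordinates along the orbit of $1\in Z$ gives a point with finite orbit which agrees with $(y,\theta)$ on $B$.
\end{proof}

We now describe three operations that turn a template $\CT$ over $S$ into a new template $\CT'$. Each comes with a continuous $\F_S$-equivariant map $X(\CT')\to X(\CT)$. Unless stated otherwise, a new type built from an old type $\omega$ inherits the old labels, the set $A(\omega)$ and the weight of $\omega$. The map then restricts a configuration to $\F_S$ and forgets the new data.

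The first operation, \textit{adding the coordinate $l$ with period $k$}, is defined when $l$ lies in no $A(\omega)$. Add a generator $s_l$ and take the types $\Omega\times\Z/k$. We call the second entry the \textit{counter}. Put $\inn_{s_l}(\omega,i)=i$ and $\out_{s_l}(\omega,i)=i+1$, and put $A(\omega,0)=A(\omega)\cup\{l\}$.

\begin{lem}\label{lem:op1}
Suppose that $\CT'$ is $(n,J)$-feasible. Then $\CT$ is $(n,J)$-feasible, and it is $(n-1,J)$-feasible if $l\in J$.
\end{lem}
\begin{proof}
The new terms in \eqref{eq:feas} at the type $(\omega,i)$ add up to an integer that depends only on $i$. The sum of these integers over $i$ is $1$ if $l\in J$ and $0$ otherwise. So one of them is at least $1$, respectively at least $0$. Use \eqref{eq:feas} for this $i$.
\end{proof}

Note that the new coordinate has density $1/k$, but costs a whole unit however large $k$ is. This is the source of our examples.

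The second operation, \textit{inserting $Z$ at level $j$}, depends on a finite non-empty $\F_S$-set $Z$ and on $j\geq1$. Put $m=j|Z|+1$, add a generator $t$, and take the types $(\Omega\times\{1,\dots,m\})\sqcup Z$. For $z\in Z$ and $s\in S$, use the new labels $\inn_s(z)=z$ and $\out_s(z)=sz$. Put $A(z)=\emptyset$, and give $z$ the weight $\sum_\omega w(\omega)$. The \textit{position} of the type $(\omega,i)$ is $i$, and that of the type $z$ is $z$. Fix a cyclic permutation $\sigma$ of all the positions $\{1,\dots,m\}\sqcup Z$. A type with position $p$ has $\inn_t=p$ and $\out_t=\sigma(p)$. All positions have the same total weight, so this is a template.

For this operation, the map $X(\CT')\to X(\CT)$ also depends on an equivariant map $\zeta:Z\to X(\CT)$. It sends every point with $y_1=z\in Z$ to $\zeta(z)$, and is the forgetful map elsewhere. The image of every $t$-orbit contains $\zeta(Z)$.

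\begin{lem}\label{lem:op2}
If $n\leq j$ and $\CT'$ is $(n,J)$-feasible, then so is $\CT$.
\end{lem}
\begin{proof}
The integers $u(p)=\varphi_t(p)-\varphi_t(\sigma(p))$ have sum zero. Summing \eqref{eq:feas} over the types $z\in Z$ gives $\sum_zu(z)\leq n|Z|<m$. Hence $\sum_{i=1}^mu(i)>-m$, so $u(i)\geq0$ for some $i$. Use \eqref{eq:feas} for the types $(\omega,i)$.
\end{proof}

The third operation, \textit{freeing the ball of radius $j$}, adds no generator. Write $S=\{z_1,\dots,z_q\}$ with $q\geq1$, and put $\delta=1/(2q)$. Choose a prime $p\equiv1\pmod4$ with $\delta(p-1)>2\sqrt p+2$, and apply Theorem \ref{thm:lps} with $R=j(2q+1)$. Put $B=\{c_i^{\pm1}:i\geq2\}$, and put $B_s=c_1^iBc_1^i$ for $s=z_i$. These sets have two properties.
\begin{enumerate}[label=(\alph*)]
\item If $P,Q\subset I$ have density at least $\delta$, then $B_sP\cap Q\neq\emptyset$. Indeed, $\sum_{b\in B_s}b$ has norm at most $2\sqrt p+2$ on functions of sum zero, so
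\[\sum_{b\in B_s}|bP\cap Q|\geq(p-1)\frac{|P||Q|}{|I|}-(2\sqrt p+2)\sqrt{|P||Q|}>0.\]
\item Take a non-empty reduced word in $S$ of length at most $j$, and replace each letter $s^{\pm1}$ by an element of $B_s^{\pm1}$. The product is non-trivial in $I$. Indeed, consecutive letters from $B$ remain separated by a non-zero power of $c_1$, and the total length is at most $R$.
\end{enumerate}
The new types are the tuples $(\omega,\iota,(b_s,b_s')_{s\in S})$ with $\iota\in I$ and $b_s,b_s'\in B_s$. Their labels in $E_s\times I\times B_s$ are
\[\out_s=(\out_s\omega,\iota,b_s),\qquad\inn_s=(\inn_s\omega,(b_s')^{-1}\iota,b_s').\]
With the inherited weights this is a template. Along an edge from $g$ to $sg$, the entry $\iota$ is multiplied on the left by an element of $B_s$. By (b), no non-trivial element of length at most $j$ has a fixed point in $X(\CT')$.

\begin{lem}\label{lem:op3}
If $\CT'$ is $(n,J)$-feasible, then so is $\CT$.
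\end{lem}
\begin{proof}
Let $\varphi_s'$ witness feasibility. For $\lambda\in E_s$ and $\iota\in I$ put
\[\alpha_s(\lambda,\iota)=\min_{b\in B_s}\varphi_s'(\lambda,\iota,b),\qquad\beta_s(\lambda,\iota)=\max_{b\in B_s}\varphi_s'(\lambda,b^{-1}\iota,b).\]
Then $\beta_s(\lambda,b\iota)\geq\alpha_s(\lambda,\iota)$ for $b\in B_s$. Choosing $b_s$ and $b_s'$ optimally in \eqref{eq:feas} gives
\[|A(\omega)\cap J|+\sum_s\big(\beta_s(\inn_s\omega,\iota)-\alpha_s(\out_s\omega,\iota)\big)\leq n\]
for all $\omega$ and $\iota$. Let $\varphi_s(\lambda)$ be the largest integer $v$ such that $\{\iota:\alpha_s(\lambda,\iota)\geq v\}$ has density at least $\delta$. Then $\alpha_s(\lambda,\cdot)\leq\varphi_s(\lambda)$ off a set of density less than $\delta$. By (a), also $\beta_s(\lambda,\cdot)\geq\varphi_s(\lambda)$ off a set of density less than $\delta$. Given $\omega$, choose $\iota$ outside the $2q$ exceptional sets for its labels. This yields \eqref{eq:feas} for $\CT$.
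\end{proof}

\begin{thm}\label{thm:min}
There is a free minimal action $\F_\infty\curvearrowright X$ on a compact metrizable space, with an invariant probability measure and $\dim(X,\F_\infty)=0$, which is not shift embeddable.
\end{thm}
\begin{proof}
We define templates $\CT_j(k)$ over $S_j=\{t_1,s_1,\dots,t_j,s_j\}$ for all $j\geq0$ and $k\geq1$, and we put $X_j=X(\CT_j(2^j))$. Let $\CT_0(k)$ have no generators and one type, with $A=\emptyset$. Suppose the templates $\CT_{j-1}(k)$ and maps $X_{j-1}\to\dots\to X_0$ have been defined. By Lemma \ref{lem:per}, there is a finite invariant set $Z_j\subset X_{j-1}$ whose image in each $X_i$ with $i<j$ is $1/j$-dense in the image of $X_{j-1}$. We obtain $\CT_j(k)$ from $\CT_{j-1}(k)$ in three steps, making the same auxiliary choices for all $k$.
\begin{enumerate}[label=(\roman*)]
\item Insert the $\F_{S_{j-1}}$-set $Z_j$ at level $j$, with new generator $t_j$.
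\item Add the coordinate $j$ with period $k$, with new generator $s_j$.
\item Free the ball of radius $j$.
\end{enumerate}
Reducing all counters modulo $2^{j-1}$ and keeping $\theta$ defines an equivariant map $X_j\to X(\CT_j(2^{j-1}))$. Compose it with the maps attached to the three operations, taking for $\zeta$ the inclusion of $Z_j$. This gives a continuous $\F_{S_{j-1}}$-equivariant map $X_j\to X_{j-1}$. The inverse limit $X$ is a non-empty compact metrizable space on which $\F_\infty=\bigcup_j\F_{S_j}$ acts.

The action is free by (iii). By (i), the image in $X_{j-1}$ of every orbit contains $Z_j$, so the action is minimal. The $\F_{S_j}$-invariant probability measures on $X_j$ form a compact set, which is non-empty by Lemma \ref{lem:per}. A point in the inverse limit of these sets is an invariant probability measure on $X$.

We next compute the dimension. For $1\leq l\leq j$, let $L_{j,l}\subset X_j$ be the clopen set where $l\in A(y_1)$. Along the $s_l$-orbit of a point of $L_{j,l}$, the counter for $l$ runs through $\Z/2^j$. Hence $L_{j,l}$ has measure at most $2^{-j}$ for every invariant measure. Induction on $j$ also gives the following.
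\begin{enumerate}[label=($*$)]
\item For $l\leq i\leq j$, the function $\theta_1(l)$ on $X_i$, pulled back to $X_j$, agrees with $\theta_1(l)$ on $L_{j,l}$ and is locally constant off $L_{j,l}$.
\end{enumerate}
Indeed, the map $X_j\to X_{j-1}$ is locally constant where the type at $1$ comes from $Z_j$. Elsewhere it preserves $\theta_1(l)$, which is zero off $L_{j,l}$, and it sends $L_{j,l}$ into $L_{j-1,l}$.

Let $\CU$ be a finite open cover of $X$. There are $i$ and a finite set $F\subset\F_{S_i}$ such that $\CU$ is refined by the pullback of a finite open cover $\CU_0$ of $X_i$ whose members depend only on the entries at $F$. By ($*$), these entries are locally constant on $X_j$ outside the clopen set $L=\bigcup_{g\in F}\bigcup_{l\leq i}g^{-1}L_{j,l}$. So the pullback of $\CU_0$ to $X_j$ has a refinement which is a clopen partition off $L$ and has order less than $|\CU_0|$ on $L$. The integral of its order against any invariant measure is at most $|\CU_0||F|i2^{-j}$. Letting $j\to\infty$ gives $\dim(X,\F_\infty)=0$.

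Finally, suppose that $I_f$ is injective for a continuous $f:X\to[0,1]^n$ with $n\geq1$. Put $J=\{n,\dots,2n\}$. Call a pair of points of $X$, or of $X_j$ with $j\geq2n$, \textit{distant} if their images in $X_{2n}$ satisfy $|\theta_1(l)-\theta_1'(l)|=1$ for some $l\in J$. By compactness, there are a finite set $W\subset\F_\infty$ and $\eta>0$ such that $\max_{h\in W}\|f(hx)-f(hx')\|>2\eta$ for all distant pairs in $X$. Choose $i\geq2n$ with $W\subset\F_{S_i}$ and a continuous $f_0:X_i\to\R^n$ whose pullback to $X$ is within $\eta$ of $f$.

For $j\geq i$, consider the distant pairs in $X_j$ that are not separated by the pullback of any $f_0\circ h$ with $h\in W$. They form an inverse system of compact sets with empty limit, so for some $j$ there are none. By ($*$) and Theorem \ref{thm:obs}, the template $\CT_j(2^j)$ is $(n,J)$-feasible. Now undo the stages $j,j-1,\dots,n$ by Lemmas \ref{lem:op3}, \ref{lem:op1} and \ref{lem:op2}. The last lemma applies because all these levels are at least $n$. The bound drops by one at each of the $n+1$ stages in $J$. Thus $\CT_{n-1}(2^j)$ is $(-1,J)$-feasible, which is impossible.
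\end{proof}

By Theorem \ref{thm:mey}, this action has the small boundary property, which completes the proof of Theorem B.

\begin{thm}\label{thm:rank}
For every $r\geq2$ there is a free action $\F_r\curvearrowright X$ with $\dim(X,\F_r)=0$ which does not embed into $([0,1]^{r-1})^{\F_r}$.
\end{thm}
\begin{proof}
Start from the template with no generators, one type and $A=\emptyset$. Add the coordinates $1,\dots,r$ with period $k$ to obtain $\CT_0(k)$. For $j\geq1$, obtain $\CT_j(k)$ from $\CT_{j-1}(k)$ by freeing the ball of radius $j$. Let $X$ be the inverse limit of the $\F_r$-spaces $X(\CT_j(2^j))$, with maps as above. Exactly as in Theorem \ref{thm:min}, the action is free, has an invariant probability measure, and has dimension zero. Put $J=\{1,\dots,r\}$. The same compactness argument shows that an embedding into $([0,1]^n)^{\F_r}$ makes some $\CT_j(2^j)$ an $(n,J)$-feasible template. By Lemmas \ref{lem:op3} and \ref{lem:op1}, the initial template is then $(n-r,J)$-feasible. Hence $n\geq r$.
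\end{proof}

Theorems \ref{thm:fg} and \ref{thm:min} suggest the following question.

\begin{ques}
Which countable groups admit an action of finite dimension that is not shift embeddable?
\end{ques}

\end{document}
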